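\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{class}{Classification of Simple Modules}
\newtheorem*{quiv}{Theorem on Quiver Structure}
\newtheorem*{loccoh}{Theorem on Local Cohomology}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\defi}[1]{{\upshape\sffamily #1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\la}{\lambda}
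\newcommand{\oo}{\otimes}
\newcommand{\bw}{\bigwedge}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\opmod}{\operatorname{mod}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\SL}{SL}
\numberwithin{equation}{section}

\title[Equivariant $\D$-modules on representations]{Equivariant $\D$-modules on representations with finitely many orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be any representation of a connected reductive group $G$ with finitely many orbits. We construct all simple $G$-equivariant $\D_X$-modules by induction from clean local systems. We determine the quiver with relations of the category of equivariant coherent $\D_X$-modules: it is the quadratic dual of an explicit algebra of Hecke type. The (iterated) local cohomology modules with support in orbit closures, and hence the Lyubeznik numbers, are given by the linear strands of minimal resolutions over corners of this algebra. Under a condition on stabilizers, which holds for graded Lie algebras and for Dynkin quivers, we also obtain a formula for the characters of all simple modules.
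\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $G$ be a connected reductive group over $\C$ with Lie algebra $\g$, and let $X$ be a finite-dimensional representation of $G$ with finitely many orbits. The familiar examples are the following.
\begin{itemize}
\item The part $\fk_1$ of a $\Z$-graded semisimple Lie algebra $\fk$, where $\g=\fk_0$. Spaces of matrices, binary cubics and $\bw^3\C^n$ for $n\leq 8$ arise in this way, as do all irreducible examples outside a short list \cite{Kac}.
\item The representation spaces of Dynkin quivers.
\item The spherical representations.
\end{itemize}
There are many others, and no classification is used below.

Put $S=\C[X]$, and let $\opmod_G(\D_X)$ be the category of $G$-equivariant coherent $\D$-modules on $X$. It is known to be the category of representations of some finite quiver with relations \cite{Vil,LW}. Three problems have been studied for it: to construct the simple objects and find their characters (cf.\ Open Problem 3 in \cite[Section 6]{MV}), to find the quiver, and to compute local cohomology with support in orbit closures. The answers have been obtained one family at a time: for matrices \cite{Rai,RW,LR}, irreducible spherical representations \cite{LW}, binary cubics \cite{LRW}, $\bw^3\C^6$ and its subexceptional relatives \cite{LP1,LWe}, and $2\times2\times n$ hypermatrices \cite{LP2}. See also \cite{Per} for local cohomology on Hermitian symmetric spaces. Here we treat all $X$ at once.

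A cocharacter $\la$ of $G$ determines a parabolic subgroup $P_\la$ with Levi factor $L_\la$, and subspaces $X^\la\subset X^{\la\geq0}$ on which $\la$ has zero, resp.\ nonnegative, weights. An $L_\la$-equivariant module $N$ on $X^\la$ pulls back to $G\times_{P_\la}X^{\la\geq0}$, and we denote its direct image on $X$ by $\Ind_\la N$. Up to a shift, $\Ind_\la$ has a right adjoint $\Res_\la$.

A \defi{cuspidal datum} $(Z,C)$ consists of a torus $Z\subset G$, with centralizer $L$, and a simple $L$-equivariant $\D$-module $C$ on $X^Z$, subject to two conditions: $Z$ is the largest central torus of $L$ acting trivially on $X^Z$, and $\Res_\mu C=0$ for each cocharacter $\mu$ of $L$ that does not factor through $Z$. For example, a maximal torus $T$ has $X^T=0$ and gives the datum $(T,\C)$.

\begin{class}
Every simple object of $\opmod_G(\D_X)$ is a direct summand of a cohomology module of $\Ind_\la C$, where $(Z,C)$ is a cuspidal datum, unique up to conjugacy, and $\la$ is a cocharacter of $Z$ with $L_\la=L$ and $X^\la=X^Z$.

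For every cuspidal datum we have $\dim X^Z=\dim L/Z$, and $C$ is the clean extension of a local system on an orbit whose stabilizers in $L/Z$ have unipotent identity component.
\end{class}

For $X=\fk_1$ and for Dynkin quivers this is due to Lusztig \cite{Lu95,Lu90}. His proofs rely on $\mathfrak{sl}_2$-triples and on the structure of quiver representations, which have no counterpart for general $X$. The general answer also has new features: in the graded case $C$ has full support, whereas in Example \ref{ex:cusp} it is supported on a hypersurface.

The quiver is governed by an algebra $\bH(Z,C)$, which we now define. Let $\z$ be the Lie algebra of $Z$, let $R=\Sym(\z^*)$ with $\z^*$ in degree $2$, and let $\K$ be the fraction field of $R$. The kernels of the nonzero weights of $Z$ on $\g\oplus X$ are the \defi{walls}. They cut the real form of $\z$ into \defi{chambers}. For chambers $\fc,\fc'$, we count with multiplicity the weights that are positive on $\fc'$ and negative on $\fc$, and put
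\[
n(\fc',\fc)=\#\{\text{such weights in }X\}-\#\{\text{such weights in }\g\}.
\]
If $\fc,\fc'$ are adjacent across a wall $H=\{z_H=0\}$, then $d_H=n(\fc',\fc)+n(\fc,\fc')$ depends only on $H$.

Let $W$ be the stabilizer of $C$ in $N_G(Z)/L$. Its projective action on $C$ defines a twisted group algebra $\K[W]$, with $\K$-basis $(u_w)$, in which $u_wf=w(f)u_w$ and $u_wu_{w'}\in\C^*u_{ww'}$. We will see that $d_H\in\{-2,0,1\}$, and that $W$ contains a reflection $s_H$ in each wall with $d_H=-2$. These reflections have lifts $u_H\in\C^*u_{s_H}$ with $u_H^2=1$ and $u_wu_Hu_w^{-1}=u_{wH}$. The choice of such lifts does not affect the isomorphism class of the algebra below.

We define $\bH(Z,C)$ as the algebra of matrices over $\K[W]$, with rows and columns indexed by the chambers, generated by
\begin{equation}\label{eq:gens}
f\,\mathbf 1_{\fc,\fc}\quad(f\in R),\qquad u_w\mathbf 1_{w\fc,\fc}\quad(w\in W),\qquad \psi_{\fc',\fc}\mathbf 1_{\fc',\fc}\quad(\fc,\fc'\text{ adjacent}).
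\end{equation}
Here $\mathbf 1_{\fc',\fc}$ is a matrix unit and, with $H$ the wall between $\fc$ and $\fc'$,
\[
\psi_{\fc',\fc}=\begin{cases} z_H^{\,n(\fc',\fc)} & \text{if } d_H\geq0,\\ z_H^{-1}(1-u_H) & \text{if } d_H=-2.\end{cases}
\]
The generators have degrees $\deg f$, $0$ and $d_H$, respectively. For instance, for $\bw^3\C^6$ and the datum $(T,\C)$, the group $W$ is the symmetric group on six letters, and there are $15$ walls with $d_H=-2$ and $20$ walls with $d_H=1$.

Let $\bH$ be the product of the $\bH(Z,C)$ over the conjugacy classes of cuspidal data. Each simple graded right $\bH$-module turns out to be finite-dimensional, with a unique shift whose grading is symmetric about $0$. Let $P_a$ run over the projective covers of these symmetric modules, and let $A=\End_{\bH}(\bigoplus_aP_a)$, with idempotents $e_a$.

\begin{quiv}
The $P_a$ are in bijection with the simple objects $M_a$ of $\opmod_G(\D_X)$. The algebra $A$ is nonnegatively graded with $A_0=\bigoplus_a\C e_a$, and
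\[
\opmod_G(\D_X)\cong\rep(Q,I).
\]
Here the arrows of $Q$ from $a$ to $b$ form a basis of $(e_bA_1e_a)^*$, and $I$ is the image of the dual of multiplication,
\[
A_2^*\longrightarrow(A_1\oo_{A_0}A_1)^*.
\]
In particular, the relations are always quadratic. Moreover, $Q$ is bipartite.
\end{quiv}

For the datum $(T,\C)$, algebras of this shape describe the extensions between induced constant sheaves in \cite{VV,Sau,Web}, and graded Hecke algebras play the same role for graded Lie algebras \cite{Lu88,Lu95}. What we add is that for every $X$ the algebras $\bH(Z,C)$ account for all simple modules, and that they have the form \eqref{eq:gens} for all cuspidal data. We pass from $A$ to the abelian category by formality, in the manner of \cite{RR,PV,ES,Ant}, and by the relation between linear complexes and quadratic duals \cite{MOS,Sch}.

The same algebra computes local cohomology. For a closed $G$-stable subset $Y\subset X$, let $e_Y$ be the sum of the $e_a$ with $M_a$ supported in $Y$, and put $A_Y=e_YAe_Y$.

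\begin{loccoh}
The minimal graded projective resolution $F_\bullet$ of the right $A_Y$-module $e_bAe_Y$ is finite, and $H^i_Y(M_b)$ is the representation of $(Q,I)$ given by the $i$-th linear strand of $F_\bullet$. In particular, if $\C_a$ denotes the simple module at $a$, then
\[
[H^i_Y(M_b):M_a]=\sum_p\dim\Tor_p^{A_Y}(e_bAe_Y,\C_a)_{p+i}.
\]
Repeating the construction gives all iterated local cohomology modules.
\end{loccoh}

This determines the $\D$-module structure, and not only the composition factors. For monomial ideals, a link between local cohomology and linear strands is known from \cite{AV}. The multiplicities above in turn give the characters of all simple modules (Theorem \ref{thm:char}).

We point out the limits of these results. The character formula needs a condition on the stabilizers, which holds for $\fk_1$ and for Dynkin quivers but not always. The three theorems above need no hypothesis. They take the list of cuspidal data as input, and the last one also takes the supports of the $M_a$.

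The main difficulty is to show that a simple module which is not induced has vanishing restrictions. This is false if there are infinitely many orbits, as the $\D$-module of a line in $\C^2$ shows for $G=\C^*$. We compactify the action map $G\times X\to X\times X$, show that the boundary is invisible to a suitable injective object, and apply the decomposition theorem. The compactification is suggested by work on pseudo-identity functors \cite{DG,GY,Yuan}.

Section \ref{sec:prelim} collects the facts that we need on equivariant $\D$-modules, quivers and induction. Section \ref{sec:cat} contains the proofs of the first two theorems. Section \ref{sec:char} treats characters, and Section \ref{sec:loccoh} treats local cohomology and Lyubeznik numbers.

\section{Preliminaries}\label{sec:prelim}

\subsection{Representations and characters}
Every $M\in\opmod_G(\D_X)$ contains each irreducible representation $V$ of $G$ with finite multiplicity \cite[Proposition 3.14]{LW}. We denote this multiplicity by $\langle[M],V\rangle$.

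For a cocharacter $\la$, the group $L_\la$ has finitely many orbits on $X^\la$. Indeed, for $x\in X^\la$ we have $\g x\cap X^\la=\g^\la x$, so $L_\la x$ is open in $Gx\cap X^\la$. Thus our results apply to $(L_\la,X^\la)$ as well. We write $X^{\la>0}$ for the sum of the positive weight spaces.

\subsection{Equivariant $\D$-modules}
Let $D_G(X)$ be the bounded constructible equivariant derived category \cite{BL}. By the Riemann--Hilbert correspondence, we identify its perverse heart with $\opmod_G(\D_X)$ \cite[Section 11.6]{HTT}. Local cohomology with support in $i:Y\hookrightarrow X$ then becomes the perverse cohomology of $i_*i^!$. The simple objects $M_a$ are indexed by pairs $a=(O_a,\cL_a)$ of an orbit and an irreducible equivariant local system on it. They generate $D_G(X)$, which is idempotent complete. All the $\cL_a$ have finite monodromy, so the decomposition theorem and the relative hard Lefschetz theorem \cite{BBD} apply to them.

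We write $\Hom^*=\bigoplus_n\Hom^n$, $\DD$ for Verdier duality, and $K\oo^!N=\Delta^!(K\boxtimes N)$. Then $\Hom^*_G(K,N)=H^*_G(X,\DD K\oo^!N)$. If $P'\subset P$ are algebraic groups, $s:Y\to P\times_{P'}Y$ is the inclusion of the fiber, and $F$ is $P$-equivariant, then
\begin{equation}\label{eq:indeq}
H^*_P(P\times_{P'}Y,F)=H^*_{P'}(Y,s^*F)=H^*_{P'}(Y,s^!F)[2\dim P/P'].
\end{equation}

The next lemma provides a derived version of injective hulls.

\begin{lemma}\label{lem:dual}
For each $b$ there is an object $T_b\in D_G(X)$ such that $\Hom^n(M_a,T_b)$ is $\C$ for $(a,n)=(b,0)$, and is zero otherwise.
\end{lemma}

\begin{proof}
We use descending induction on the dimension of $O=O_b$. Let $x\in O$, let $\alpha:G\to O$ be the orbit map, and let $j:O\to X$ be the inclusion. For $N\in D_G(O)$, the space $\Hom^n(N,\alpha_*\C)$ is dual to $H^{-n}(N_x)$. Hence $\pi_0(G_x)$ acts on $\alpha_*\C$, and a primitive idempotent of its group algebra cuts out a summand $K_0$ with $\Hom^n(N,K_0)=\Hom(\mathcal H^{-n}N,\cL_b)$.

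Put $K=j_*K_0[\dim O]$. Then $\Hom^*(M_a,K)$ has the required value unless $O\subsetneq\ol{O_a}$. In that case it is finite-dimensional and lies in positive degrees. We remove these classes one at a time.

Let $n>0$ be maximal such that there is a nonzero map $\phi:M_a\to K[n]$ for some $a$. The object $T_a$ exists by induction, and it lies in perverse degrees $\geq0$. So does the cone $K_1$ of the nonzero map $M_a\to T_a$. Maximality of $n$ gives $\Hom^{n+1}(K_1,K)=0$, so $\phi$ extends to $T_a\to K[n]$. Replacing $K$ by the cone of $T_a[-n]\to K$ removes the class $\phi$ and changes nothing else in $\bigoplus_{a'}\Hom^*(M_{a'},K)$.
\end{proof}

\subsection{Quivers}\label{sec:quivers}
Let $A$ be a nonnegatively graded algebra, finite-dimensional in each degree, with $A_0=\bigoplus_a\C e_a$. Define $(Q,I)$ from $A$ as in the Introduction. For finite-dimensional vector spaces $V_a$, an element
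\[
\partial\in\bigoplus_{a,b}\Hom(V_a,V_b)\oo e_bA_1e_a
\]
is the same as a representation of $Q$. It acts on the right $A$-module $\bigoplus_aV_a\oo e_aA$, and $\partial^2=0$ if and only if the relations $I$ hold.

A bounded complex $F_\bullet$ of finitely generated graded projective right $A$-modules is \defi{minimal} if its differential has entries in $A_{>0}$. It is \defi{linear} if each $F_p$ is generated in degree $p$. By the above, a linear complex gives a representation of $(Q,I)$. The $i$-th \defi{linear strand} $\lin_iF$ of a minimal complex is the linear complex obtained by keeping the generators of $F_p$ of degree $p+i$ and the entries of degree one between them, and then lowering internal degrees by $i$.

\subsection{Induction and restriction}
Put $P=P_\la$ and $L=L_\la$, and consider the maps $X^\la\xleftarrow{\,p\,}X^{\la\geq0}\xrightarrow{\,i\,}X$. For $N\in D_L(X^\la)$, let $\widetilde N$ be the $G$-equivariant complex on $G\times_PX^{\la\geq0}$ whose restriction to the fiber is $p^*N$. With $\pi$ the projective map from this bundle to $X$, we set
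\[
\Ind_\la N=\pi_*\widetilde N,\qquad \Res_\la M=p_*i^!M.
\]
Since $P/L$ is an affine space, restricting equivariance from $P$ to $L$ is fully faithful. Together with \eqref{eq:indeq}, this gives
\begin{align}
\Hom^*_G(\Ind_\la N,M)&=\Hom^*_L(N,\Res_\la M)[2\dim G/P],\label{eq:adj1}\\
\Hom^*_G(M,\Ind_\la N)&=\Hom^*_P(i^*M,p^*N)=\Hom^*_L(M,i_*p^*N).\label{eq:adj2}
\end{align}
If $N$ is simple, then $\Ind_\la N$ is a direct sum of shifts of simple objects. The functor $\Ind_\la$ commutes with $\DD$ up to a shift. For a cocharacter $\mu$ of $L$, base change gives $\Ind_\la\Ind_\mu=\Ind_{m\la+\mu}$ for $m\gg0$.

View $N$ as a complex on $X$ supported on $X^\la$. Restriction to the fiber, and then to $X^\la$, gives an $L$-equivariant morphism
\begin{equation}\label{eq:eta}
\eta:\Ind_\la N\longrightarrow i_*p^*N\longrightarrow N.
\end{equation}
It is natural in $N$ and compatible with composition of inductions.

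\begin{lemma}\label{lem:vanish}
For $k=1,2$, let $X_k$ be a representation with a cocharacter $\la_k$, and let $K_k$ be a constructible complex on $X_k$. Identify both $X_1^{\la_1}$ and $X_2^{\la_2}$ with a space $X_0$, and let $\iota$ be the inclusion of $V=X_1^{\la_1\geq0}\times_{X_0}X_2^{\la_2\geq0}$ in $X_1\times X_2$. If one of the $\Res_{\la_k}K_k$ is zero, then $H^*(V,\iota^!(K_1\boxtimes K_2))=0$.
\end{lemma}

\begin{proof}
By base change and the K\"unneth formula, this is the cohomology of the complex $\Res_{\la_1}K_1\oo^!\Res_{\la_2}K_2$ on $X_0$.
\end{proof}

\section{The category of equivariant coherent $\D$-modules}\label{sec:cat}

\subsection{Classification of the simple equivariant $\D$-modules}
In this subsection, $Z$ denotes the largest central torus of $G$ acting trivially on $X$. We call a simple module \defi{induced} if a shift of it is a summand of some $\Ind_\la N$, with $N$ simple and $\la$ not factoring through $Z$. The induced modules are permuted by $\DD$.

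\begin{theorem}\label{thm:cusp}
Let $M$ be a simple module that is not induced. Let $(O,\cL)$ be the corresponding pair, $j:O\to X$ the inclusion, and $x\in O$.
\begin{itemize}
\item[(a)] We have $\Res_\la M=0$ whenever $\la$ does not factor through $Z$.
\item[(b)] We have $\dim X=\dim G/Z$ and $M=j_!\cL[\dim O]=j_*\cL[\dim O]$. The group $G_x^0/Z$ is unipotent.
\item[(c)] For simple $N\not\cong M$ we have $\Hom^*(M,N)=\Hom^*(N,M)=0$. Moreover $\End^*(M)=\Sym(\z^*)$, and $H^*_G(\pt)$ acts on $M$ through restriction to $\z$.
\end{itemize}
\end{theorem}

Conversely, by \eqref{eq:adj1} a simple module satisfying (a) is not induced. So the modules satisfying (a) are also permuted by $\DD$.

We begin with the compactification. Let $G\times G$ act on $G$ by left and right translations. The map sending $g$ to the subspace $V_g=\{(gx,x)\mid x\in X\}$ of $X\oplus X$ is an equivariant morphism from $G$ to a Grassmannian. Take a projective equivariant compactification of $G$, pass to the closure of the graph of this morphism, and resolve singularities equivariantly. We obtain a smooth projective $G\times G$-variety $\ol G$ containing $G$ as a dense open subset, and a vector bundle $q:\Gamma\to\ol G$ with fibers $V_y\subset X\oplus X$. The map $\varpi:\Gamma\to X\times X$ is projective. Put
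\[
\Pi=\varpi_*\C_\Gamma[\dim G+\dim X],\qquad\delta=\dim G-\dim X.
\]
The complex $\Pi\in D_{G\times G}(X\times X)$ is self-dual. By the decomposition theorem, it is a direct sum of shifts of objects $M_a\boxtimes M_b$.

\begin{lemma}\label{lem:boundary}
Let $K\in D_G(X)$ satisfy $\Res_\la K=0$ for all $\la\neq0$. Then, naturally in $N\in D_G(X)$,
\[
\Hom^*(\Pi,K\boxtimes N)\cong\Hom^*(\DD K[-\delta],N).
\]
\end{lemma}

\begin{proof}
Put $F=\varpi^!(K\boxtimes N)$. By base change, the costalk of $q_*F$ at $y\in\ol G$ is the cohomology of the $!$-restriction of $K\boxtimes N$ to $V_y$. We claim that it vanishes for $y\notin G$.

The point $y$ is the limit of an element of $G(\C(\!(t)\!))$. By the Cartan decomposition, this element lies in $G(\C[\![t]\!])\,\la(t)\,G(\C[\![t]\!])$ for some cocharacter $\la$. By equivariance we may therefore assume that $y=\lim_{t\to0}\la(t)$, where $\la\neq0$. Then
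\[
V_y=\lim_{t\to0}\{(\la(t)x,x)\mid x\in X\}=X^{-\la\geq0}\times_{X^\la}X^{\la\geq0},
\]
and the claim follows from Lemma \ref{lem:vanish}.

Hence $H^*_{G\times G}(\Gamma,F)$ does not change when we restrict to $q^{-1}(G)=(G\times G)\times_GX$. The fiber $X$ of this bundle maps diagonally to $X\times X$. By \eqref{eq:indeq},
\[
\Hom^k(\Pi,K\boxtimes N)=H^{k-\dim G-\dim X}_{G\times G}(\Gamma,F)=H^{k+\delta}_G(X,K\oo^!N)=\Hom^{k+\delta}(\DD K,N).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cusp}]
Assume first that $Z$ is trivial, and write $M=M_b$. For $\la\neq0$ and $N$ simple, $\Ind_\la N$ is a sum of shifts of simple modules other than $M_b$. So $\Hom^*(\Ind_\la N,T_b)=0$. Since the simple modules generate, \eqref{eq:adj1} gives $\Res_\la T_b=0$.

Write $\Pi=\bigoplus_aM_a\boxtimes\Pi_a$, where each $\Pi_a$ is a sum of shifts of simple modules. By the K\"unneth formula and Lemma \ref{lem:boundary}, we have isomorphisms, natural in $N$,
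\[
\Hom(\Pi_b,N)\cong\Hom(\Pi,T_b\boxtimes N)\cong\Hom(\DD T_b[-\delta],N).
\]
By Yoneda's lemma, $\DD T_b[-\delta]\cong\Pi_b$. So $T_b$ is a sum of shifts of simple modules, and its defining property forces $T_b\cong M_b$. This proves (a). It also shows that $\End^*(M)=\C$, and that $\Hom^*(N,M)=0$ for simple $N\not\cong M$. Applying this to $\DD M$ gives $\Hom^*(M,N)=0$, which proves (c).

We have found that the only summand of $\Pi$ with first factor $M$ is $M\boxtimes\DD M[-\delta]$. Likewise, the only one with first factor $\DD M$ is $\DD M\boxtimes M[-\delta]$. Self-duality of $\Pi$ gives $\delta=-\delta$, so $\delta=0$.

By (c), the sums of shifts of $M$ form a direct factor of the category $D_G(X)$. The object $j_!\cL[\dim O]$ is indecomposable and maps nontrivially to $M$, so it is isomorphic to $M$. The dual argument applies to $j_*$. Now
\begin{equation}\label{eq:end}
\End^*(M)=H^*_{G_x}(\pt,\End\cL_x)\supset H^*_{G_x}(\pt).
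\end{equation}
The left side is $\C$, so $G_x^0$ contains no nontrivial torus. This proves (b).

In general, we apply the above to $G/Z$. This group has the same equivariant modules as $G$, and each of its cocharacters has a multiple that lifts to $G$. So (a) and (b) follow. The vanishing in (c) follows from the Leray spectral sequence of $[X/G]\to[X/(G/Z)]$. Finally, $G_x^0$ is the product of the central torus $Z$ and a unipotent group, so \eqref{eq:end} gives the rest of (c).
\end{proof}

\begin{proof}[Proof of the Classification of Simple Modules]
We use induction on $\dim G+\dim X$ and compose inductions. By Theorem \ref{thm:cusp}, every simple module is a summand, up to a shift, of some $\Ind_\la C$, where $C$ satisfies (a) for $(L_\la,X^\la)$. The largest central torus of $L_\la$ acting trivially on $X^\la$ contains the image of $\la$. Its centralizer is therefore $L_\la$, its fixed space is $X^\la$, and together with $C$ it forms a cuspidal datum. The properties of $C$ are given by Theorem \ref{thm:cusp}(b). Uniqueness follows from Proposition \ref{prop:mackey} below.
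\end{proof}

\begin{example}\label{ex:cusp}
Let $G=\SL_2\times\C^*$ act on $X=\C^2\oplus\C^2$ by $(g,t)(v,v')=(tgv,t^3gv')$. There are five orbits, one of which is $O=\{(v,cv)\mid v\neq0,\ c\neq0\}$, of codimension one. The local system $\sqrt c$ on $O$ is equivariant. The corresponding simple module $M$ has monodromy $-1$ under the scaling of $v$ and under the scaling of $v'$, and the same holds for each $\Res_\la M$.

The four weights of $X$ are pairwise independent. So for $\la\neq0$ one of the two scalings acts trivially on $X^\la$, which forces $\Res_\la M=0$. Thus $(1,M)$ is a cuspidal datum, although $M$ does not have full support.
\end{example}

\subsection{Extensions between induced modules}
From now on $(Z,C)$ is a cuspidal datum, and we use the notation of the Introduction. By Theorem \ref{thm:cusp}(c) we have $R=\End^*_L(C)$. For a chamber $\fc$, put $J_\fc=\Ind_\la C$, where $\la$ is any cocharacter of $Z$ in $\fc$. The ring $R$ acts on $J_\fc$ by functoriality.

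The following is an instance of the Mackey filtration; see \cite{BH} for its general form. We include the proof, since we need it again in Proposition \ref{prop:formal}.

\begin{prop}\label{prop:mackey}
There are no nonzero morphisms of any degree between complexes $J_\fc$ attached to nonconjugate cuspidal data. For chambers $\fc,\fc'$ of one datum, $\Hom^*(J_\fc,J_{\fc'})$ is a free module over the ring $R$ acting on $J_{\fc'}$. It has one generator of degree $2n(\fc',w\fc)$ for each $w\in W$.
\end{prop}

\begin{proof}
Consider $\Ind_\la C$ and $\Ind_{\la'}C'$, for data $(Z,C)$ and $(Z',C')$. After conjugation, $Z$ and $Z'$ lie in one maximal torus $T$. Put $P'=P_{\la'}$, and let $p'$ be the projection from $X^{\la'\geq0}$ to $X^{\la'}$.

We compute $\Hom^*(\Ind_\la C,\Ind_{\la'}C')$ by \eqref{eq:adj2} and proper base change, filtering $\pi^{-1}(X^{\la'\geq0})$ by the $P'$-orbits in $G/P_\la$. Take the orbit through $g\in N_G(T)$. Put $\mu=g\la g^{-1}$, and let $C_\mu$ be the translate of $C$ to $X^\mu$. The corresponding stratum is $P'\times_BV$, where $B=P'\cap P_\mu$ and $V=X^{\mu\geq0}\cap X^{\la'\geq0}$.

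Let $\phi:V\to X^\mu\times X^{\la'}$ be the pair of projections. By \eqref{eq:indeq} and the identity $p'^*=p'^![-2\dim X^{\la'>0}]$, the stratum contributes
\begin{equation}\label{eq:piece}
H^*_B\big(V,\phi^!(\DD C_\mu\boxtimes C')\big)\big[2\dim P'/B-2\dim X^{\la'>0}\big].
\end{equation}
The linear map $\phi$ has kernel $X^{\mu>0}\cap X^{\la'>0}$. Its image is the fiber product of $(X^\mu)^{\la'\geq0}$ and $(X^{\la'})^{\mu\geq0}$ over $X^\mu\cap X^{\la'}$. By Lemma \ref{lem:vanish}, the contribution is zero unless both $\Res_{\la'}\DD C_\mu$ and $\Res_\mu C'$ are nonzero.

In the remaining case, $\la'$ factors through $gZg^{-1}$ and $\mu$ factors through $Z'$. So $L_\mu=L_{\la'}$ and $X^\mu=X^{\la'}$, and therefore $gZg^{-1}=Z'$. Then $B$ is an extension of $L_{\la'}$ by a unipotent group, and \eqref{eq:piece} becomes $\Hom^*_{L_{\la'}}(C_\mu,C')[-2m]$, where
\[
m=\dim X^{\la'>0}-\dim(X^{\mu>0}\cap X^{\la'>0})-\dim P'/B.
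\]
By Theorem \ref{thm:cusp}(c), this is zero unless $C_\mu\cong C'$, which proves the first assertion.

If the two data are equal, the surviving orbits are those through representatives of the elements $w\in W$. They are distinct by the Bruhat decomposition. For such an orbit $m=n(\fc',w\fc)$, so it contributes $R[-2n(\fc',w\fc)]$. All contributions lie in even degrees, so the long exact sequences of the filtration split into short ones.
\end{proof}

\subsection{The Hecke algebra}
Put $m_\fc=\dim G/P_\la+\dim X^{\la>0}$ for $\la\in\fc$. Then $J_\fc[m_\fc]$ is the direct image of a simple perverse sheaf.

\begin{theorem}\label{thm:hecke}
There is an isomorphism of graded algebras $\End^*\big(\bigoplus_\fc J_\fc[m_\fc]\big)\cong\bH(Z,C)$.
\end{theorem}

We first embed the left side in a matrix algebra. For each $w\in W$, fix a representative $\dot w\in N_G(Z)$ and an isomorphism $\dot w_*C\cong C$. For $M\in D_G(X)$ put
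\[
\Phi(M)=\K\oo_R\Hom^*_L(M,C),
\]
with $C$ viewed as a complex on $X$. Translation by $\dot w$, followed by the chosen isomorphism, defines an operator $u_w$ on $\Phi(M)$. Since $L$ acts trivially and $C$ is simple, these operators make $\Phi(M)$ a left module over the twisted group algebra $\K[W]$. Precomposition with a morphism in $D_G(X)$ is $\K[W]$-linear. Let $\eta_\fc\in\Phi(J_\fc)$ be the morphism \eqref{eq:eta}.

The same choices give isomorphisms $\theta_w:J_\fc\to J_{w\fc}$, through the map $[g,x]\mapsto[g\dot w^{-1},\dot wx]$ between the two vector bundles. By construction,
\begin{equation}\label{eq:theta}
\eta_{w\fc}\circ\theta_w=u_w\eta_\fc,\qquad \eta_\fc\circ f=f\eta_\fc\quad(f\in R).
\end{equation}

\begin{lemma}\label{lem:embed}
The $\K[W]$-module $\Phi(J_\fc)$ is free on $\eta_\fc$. The formula $\eta_{\fc'}\circ h=\rho(h)\eta_\fc$ defines injective, homogeneous, $R$-linear maps
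\[
\rho:\Hom^*(J_\fc,J_{\fc'})\longrightarrow\K[W],
\]
where $\deg u_w=0$. They are compatible with composition, and $\rho(\theta_w)=u_w$.
\end{lemma}

\begin{proof}
Let $\la\in\fc'$. The cone of $i_*p^*C\to C$ is, up to a shift, an extension by zero from $X^Z\times(X^{\la>0}\setminus0)$. It is therefore killed by the $L$-equivariant Euler class of $X^{\la>0}$. This class acts on $C$ as a product of nonzero weights of $Z$, which is invertible in $\K$. By \eqref{eq:adj2}, composition with $\eta_{\fc'}$ is thus an isomorphism
\[
\K\oo_R\Hom^*(M,J_{\fc'})\cong\Phi(M).
\]
By Proposition \ref{prop:mackey}, $\Phi(J_\fc)$ has dimension $|W|$ over $\K$, and $\eta_\fc\neq0$.

By \eqref{eq:theta} we have $(u_w\eta_\fc)\circ f=w(f)\,u_w\eta_\fc$. Since $W$ acts faithfully on $\z$, the $u_w\eta_\fc$ are eigenvectors with distinct characters, so they form a basis. The map $\rho$ is injective because its source is free over $R$. The other assertions follow from the definition and \eqref{eq:theta}.
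\end{proof}

\begin{lemma}\label{lem:wall}
For each wall we have $d_H\in\{-2,0,1\}$. If $d_H=-2$, then $W$ contains a reflection $s_H$ in $H$. These reflections have involutive lifts $u_H$, permuted by conjugation, such that $\psi_{\fc',\fc}\in\rho\big(\Hom^*(J_\fc,J_{\fc'})\big)$ for all adjacent chambers $\fc,\fc'$.
\end{lemma}

\begin{proof}
Let $\nu$ be a cocharacter of $Z$ in the relative interior of the common facet of $\fc$ and $\fc'$, and let $Z_H\subset Z$ be the subtorus corresponding to $H$. Then $(Z/Z_H,C)$ is a cuspidal datum for the action of $L_\nu/Z_H$ on $X^\nu$. It has two chambers. Their complexes $J_-,J_+$ satisfy $J_\fc=\Ind_\nu J_-$ and $J_{\fc'}=\Ind_\nu J_+$.

The morphism \eqref{eq:eta} for $\nu$ is natural and $L_\nu$-equivariant, so $\rho(\Ind_\nu h)=\rho(h)$ for $h\in\Hom^*(J_-,J_+)$. We may therefore assume that $R=\C[z]$, so that $|W|\leq2$. Put $n_\pm=n(\pm,\mp)$. Finiteness of the orbits gives $\dim X\leq\dim G$, while $\dim X^Z=\dim L-1$. Hence $d_H=n_++n_-\leq1$.

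Let $\mathcal E=\rho(\End^*J_+)$. The ring $\mathcal E\cap\C(z)$ is finite over $\C[z]$, so
\begin{equation}\label{eq:integral}
\mathcal E\cap\C(z)=\C[z].
\end{equation}
If $W$ is trivial, Proposition \ref{prop:mackey} shows that $\rho(\Hom^*(J_\mp,J_\pm))=z^{n_\pm}\C[z]$. By \eqref{eq:integral} we get $d_H\geq0$, and we are done.

Now let $W=\{1,s\}$, and choose a lift $u$ of $s$ with $u^2=1$. The element $s$ exchanges the two chambers. So $n_+=n_-=n$, say, and $\rho(\Hom^*(J_-,J_+))=\mathcal Eu$. By \eqref{eq:integral}, the module $\mathcal E/\C[z]$ is torsion-free. By Proposition \ref{prop:mackey}, it is free on a generator of degree $2n$. Thus $\mathcal E$ has a basis $1,\tau$ over $\C[z]$ with
\[
\tau=z^n(u+c),\qquad c\in\C.
\]
If $n\geq0$, then $z^nu\in\mathcal E$, so $z^n\in\mathcal Eu$, as required.

Suppose that $n<0$. If $c=0$, then $\tau^2=\pm z^{2n}$ contradicts \eqref{eq:integral}. So $c\neq0$, and $z\tau+\tau z=2cz^{n+1}$ forces $n=-1$. Then $\tau^2=(c^2-1)z^{-2}$ forces $c=\pm1$. Hence $d_H=-2$, and exactly one lift $u_H\in\{u,-u\}$ has $z^{-1}(1-u_H)\in\mathcal E$. Multiplying this element by $u$, on either side, changes it at most by a sign. So it is the image of a morphism between $J_-$ and $J_+$ in each direction. The lifts $u_H$ are permuted by conjugation because they are uniquely characterized.
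\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hecke}]
By Lemmas \ref{lem:embed} and \ref{lem:wall}, $\rho$ embeds the endomorphism algebra in the matrix algebra, and the image contains the generators \eqref{eq:gens}. It remains to show that they generate the image.

Fix $\fc,\fc'$. For $w\in W$, choose a minimal gallery $w\fc=\fc_0,\fc_1,\dots,\fc_k=\fc'$ and put
\[
b_w=\psi_{\fc_k,\fc_{k-1}}\cdots\psi_{\fc_1,\fc_0}u_w\in\K[W].
\]
The gallery crosses each wall separating $w\fc$ from $\fc'$ once, and crosses no other wall. So $b_w$ has degree $2n(\fc',w\fc)$.

Let $\ell(w)$ be the number of these walls with $d_H=-2$. Expand $b_w$ by choosing either $1$ or $u_H$ at each of them. Choosing $1$ everywhere gives a nonzero multiple of $u_w$. Choosing $u_H$ at a step amounts to reflecting the preceding part of the gallery in $H$, which deletes that step. So any other term is a multiple of some $u_y$ for which a gallery from $y\fc$ to $\fc'$ crosses fewer than $\ell(w)$ walls with $d_H=-2$. Thus
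\[
b_w\in\K^*u_w+\sum_{\ell(y)<\ell(w)}\K u_y,
\]
and the $b_w$ are linearly independent. By Proposition \ref{prop:mackey}, they span an $R$-module with the same Hilbert series as $\Hom^*(J_\fc,J_{\fc'})$. So they span its whole image.

Finally, we have $m_{\fc'}-m_\fc=n(\fc',\fc)-n(\fc,\fc')$. After the shifts, $\psi_{\fc',\fc}$ therefore has degree $d_H$, while $\theta_w$ still has degree $0$.
\end{proof}

\begin{remark}
Two conjugation-invariant systems of involutive lifts $u_H$ differ by a $W$-invariant sign function on the walls with $d_H=-2$. The $s_H$ are the reflections of a normal Coxeter subgroup of $W$, which has a complement. So this function extends to a character $\epsilon$ of $W$. The automorphism $u_w\mapsto\epsilon(w)u_w$ then identifies the two resulting algebras, as claimed in the Introduction.
\end{remark}

\subsection{The quiver structure of $\opmod_G(\D_X)$}
Let $\mathbf J$ be the sum of the $J_\fc[m_\fc]$ over all chambers and all conjugacy classes of cuspidal data. Then $\End^*(\mathbf J)=\bH$, by Proposition \ref{prop:mackey} and Theorem \ref{thm:hecke}. By the Classification and the relative hard Lefschetz theorem,
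\[
\mathbf J\cong\bigoplus_aU_a\oo M_a,
\]
where each $U_a$ is a nonzero graded vector space that is symmetric about $0$.

Since $\Hom^{<0}(M_a,M_b)=0$ and $\Hom^0(M_a,M_b)=\delta_{ab}\C$, the simple graded right $\bH$-modules are the shifts of the $U_a^*$. The projective cover of $U_a^*$ is $P_a=\Hom^*(\mathbf J,M_a)$ (cf.\ \cite[Section 8.6]{CG}). Consequently,
\begin{equation}\label{eq:A}
e_bA_ie_a=\Hom^i(M_a,M_b).
\end{equation}
Let $\perf(A)$ be the derived category of perfect right dg modules over $A$, where $A$ has zero differential.

\begin{prop}\label{prop:formal}
There is an equivalence of triangulated categories $D_G(X)\cong\perf(A)$ sending $M_a$ to $e_aA$.
\end{prop}

\begin{proof}
We use the standard argument with weights, as in \cite[Appendix B]{PV}. Fix an isomorphism $\ol{\mathbb Q}_\ell\cong\C$. We may compute $D_G(X)$ with $\ell$-adic sheaves over $\ol{\mathbb Q}$. Indeed, the comparison functor is fully faithful \cite[Section 6.1]{BBD}, and its image contains the $M_a$ because the $\cL_a$ have finite monodromy. In this setting $D_G(X)$ has a dg enhancement that is functorial in the stack $[X/G]$ \cite{LZ}. Let $\mathcal A$ be the dg endomorphism algebra of the sum of all the unshifted complexes $J_\fc$.

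Choose a number field $k$ over which $G$ and the tori $Z$ are split, and over which $X$, the cuspidal data, the $\dot w$ and the isomorphisms $\dot w_*C\cong C$ are defined. This is possible because the local systems involved are summands of direct images along finite \'etale covers. In the proof of Proposition \ref{prop:mackey}, each shift $[2m]$ comes with the Tate twist $(m)$. Hence $H^{2i}(\mathcal A)$ has a Galois-stable filtration whose quotients are sums of copies of $\ol{\mathbb Q}_\ell(-i)$, and the odd cohomology is zero.

Take an element of the Galois group of $k$ on which the cyclotomic character is not a root of unity. It induces an $A_\infty$-automorphism $(f_n)$ of a minimal model $(H^*(\mathcal A),m_n)$. There is a scalar $\xi$, not a root of unity, such that the only eigenvalue of $f_1$ in degree $i$ is $\xi^i$.

For $n\geq2$, the operator $h\mapsto f_1h-hf_1^{\oo n}$ is therefore invertible on $n$-linear maps of degree $1-n$. Conjugating successively by $A_\infty$-isotopies, we can arrange that $f_n=0$ for all $n\geq2$. Then $f_1$ commutes with $m_n$, which has degree $2-n$. So $m_n=0$ for $n\neq2$, and $\mathcal A$ is formal.

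The summands of the $J_\fc$ generate the idempotent complete category $D_G(X)$. Hence $D_G(X)\cong\perf(\mathcal A)\cong\perf(\bH)$, and $M_a$ corresponds to $P_a$ with zero differential. The graded Morita equivalence between $\bH$ and $A$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem on Quiver Structure]
The first assertions follow from \eqref{eq:A}. By Proposition \ref{prop:formal}, the objects of $\opmod_G(\D_X)$ are the iterated extensions of the dg modules $e_aA$. These are the dg modules $(\bigoplus_aV_a\oo e_aA,\partial)$ in which the $V_a$ lie in degree $0$, and $\partial$ has entries in $A_1$ and is strictly triangular in a suitable basis. Morphisms between them have entries in $A_0$, and there are no homotopies, since $A_{-1}=0$. By Section \ref{sec:quivers}, we obtain exactly the nilpotent representations of $(Q,I)$.

The category $\opmod_G(\D_X)$ is the module category of a finite-dimensional algebra \cite[Theorem 3.4]{LW}, so its Loewy lengths are bounded. Apply this to the quotients of $\C Q/(I)$ by the powers of the arrow ideal. It follows that the graded algebra $\C Q/(I)$ is finite-dimensional, so all its representations are nilpotent.

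Finally, there are no morphisms of odd degree between the $J_\fc$. So each $M_a$ occurs in them with shifts of a single parity $\epsilon_a$, and $e_bA_1e_a=0$ when $\epsilon_a=\epsilon_b$. Hence $Q$ is bipartite.
\end{proof}

\begin{example}
For $\C^*$ acting on $\C$ by scaling, there are two chambers and one wall, with $d_H=1$. The algebra
\[
A=\bH=\begin{pmatrix}\C[z]&z\,\C[z]\\ \C[z]&\C[z]\end{pmatrix}
\]
is the path algebra of a $2$-cycle. So $Q$ is a $2$-cycle with both compositions zero.

For $\SL_2$ acting on $\C^2$, the wall has $d_H=0$, and $\bH$ is Morita equivalent to $\C[z]\rtimes\Z/2\Z$. Here $A_1=0$, so $Q$ consists of two isolated vertices.
\end{example}

\section{Characters of equivariant $\D$-modules}\label{sec:char}

For $x\in X$, choose a Levi decomposition $G_x=K_x\ltimes U_x$. Let $\fu_x$ be the Lie algebra of $U_x$, and let $N_x=X/\g x$ be the normal space to the orbit. We consider the condition
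\begin{equation}\label{eq:star}
\C[N_x]^{K_x}=\C.
\end{equation}
It implies that $\Sym N_x$ has finite $K_x$-multiplicities. For $a=(O,\cL)$ with $x\in O$ satisfying \eqref{eq:star}, and for an irreducible representation $V$ of $G$, we may therefore define
\[
\Theta_a(V)=\sum_i(-1)^i\dim\Big(V^*\oo\cL_x\oo\det N_x\oo\Sym N_x\oo\bw\nolimits^i\fu_x^*\Big)^{K_x}.
\]

\begin{theorem}\label{thm:char}
Assume that \eqref{eq:star} holds on the support of $M_b$. Then
\[
\langle[M_b],V\rangle=\sum_a\chi_{a,b}\,\Theta_a(V),\qquad \chi_{a,b}=\sum_i(-1)^i\,[H^i_{\ol{O_a}}(M_b):M_a],
\]
where the first sum is over the $a$ with $O_a\subset\ol{O_b}$. The assumption holds for all $b$ if $X=\fk_1$, or if $X$ is a representation space of a Dynkin quiver.
\end{theorem}

The Theorem on Local Cohomology expresses each $\chi_{a,b}$ as an alternating sum of Betti numbers over $A_{\ol{O_a}}$.

\begin{proof}
The stratification by orbits gives $[M_b]=\sum_O[j_{O+}j_O^!M_b]$ in the Grothendieck group. Each orbit $O$ is closed in the open set $U=X\setminus(\ol O\setminus O)$. Restricting to $U$ and using Kashiwara's equivalence, we see that $[H^i_{\ol{O_a}}(M_b):M_a]$ is the multiplicity of $\cL_a$ in $H^i(j_{O_a}^!M_b)$. So it suffices to show that, for $a=(O,\cL)$, the multiplicity of $V$ in the Euler characteristic of $j_{O+}\cL$ is $\Theta_a(V)$.

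The direct image of $\cL$ on $U$ has an exhaustive equivariant filtration by order. Its quotients are the homogeneous vector bundles $\mathcal V_k$ on $O$ with fibers $\cL_x\oo\det N_x\oo\Sym^kN_x$. We have
\[
\Hom_G(V,H^i(O,\mathcal V_k))=H^i(G_x,V^*\oo\mathcal V_{k,x})=H^i(\fu_x,V^*\oo\mathcal V_{k,x})^{K_x}.
\]
The right side is computed by the complex $(\bw^\bullet\fu_x^*\oo V^*\oo\mathcal V_{k,x})^{K_x}$, which vanishes for $k\gg0$ by \eqref{eq:star}. Since cohomology commutes with direct limits, summing over $k$ gives $\Theta_a(V)$.

For the last assertion, it is enough to find a semisimple element of the Lie algebra of $G_x$ whose eigenvalues on $N_x$ are rational, nonzero and of one sign. For $X=\fk_1$, complete $x$ to an $\mathfrak{sl}_2$-triple $(x,h,y)$ with $h\in\fk_0$ and $y\in\fk_{-1}$, and let $\zeta\in\fk_0$ be the grading element. Then $N_x\cong\fk_1\cap\ker(\operatorname{ad}y)$. The element $h-2\zeta$ kills $x$ and has eigenvalues $\leq-2$ on $N_x$.

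For a Dynkin quiver, $x$ is a representation and $N_x=\Ext^1(x,x)$. The isotypic summands $x_i$ of $x$ can be ordered so that $\Ext^1(x_i,x_j)=0$ for $i\geq j$. Take the element acting by $i$ on $x_i$.
\end{proof}

Condition \eqref{eq:star} fails for the orbit $O$ of Example \ref{ex:cusp}. We do not obtain a character formula in such cases.

\section{Local cohomology}\label{sec:loccoh}

\subsection{Local cohomology as linear strands}
Let $Y\subset X$ be closed and $G$-stable. We regard a complex of projective $A_Y$-modules as a complex over $A$ by applying $-\oo_{A_Y}e_YA$. The following statement contains the Theorem on Local Cohomology, which is the case $K_\bullet=e_bA$. It can be iterated, because its output is again a linear complex.

\begin{theorem}\label{thm:loccoh}
Let $M\in\opmod_G(\D_X)$ be the module given by a linear complex $K_\bullet$. Let $F_\bullet$ be the minimal graded projective resolution of the complex of $A_Y$-modules $K_\bullet e_Y$. Then $F_\bullet$ is finite, and $H^i_Y(M)$ is the module given by $\lin_iF$.
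\end{theorem}

\begin{proof}
For a complex of graded modules, write $\Tot(F)=\bigoplus_pF_p[p]$ for the associated dg module. Under Proposition \ref{prop:formal}, $M$ corresponds to $\Tot(K)$.

Let $i_Y$ be the inclusion of $Y$. The complexes supported on $Y$ form the thick subcategory generated by the $M_a$ with $O_a\subset Y$. This is the image of $\perf(A_Y)$ under $-\oo^L_{A_Y}e_YA$. The map $i_{Y*}i_Y^!M\to M$ becomes an isomorphism after applying $\Hom^*(M_a,-)$ for these $a$, that is, after multiplying by $e_Y$. Hence $\Tot(K)e_Y$ is a perfect dg module over $A_Y$, and
\[
i_{Y*}i_Y^!M\cong\Tot(K)e_Y\oo^L_{A_Y}e_YA\cong\Tot(F)\oo_{A_Y}e_YA.
\]
By minimality, the derived tensor product of $\Tot(K)e_Y$ with $(A_Y)_0$ is the space of generators of $F_\bullet$. It is finite-dimensional because $\Tot(K)e_Y$ is perfect. So $F_\bullet$ is finite.

A generator of $F_p$ of internal degree $q$ has degree $q-p$ in $\Tot(F)$. An entry of the differential lying in $A_k$ takes generators of degree $i$ to multiples of generators of degree $i+1-k$, and $k\geq1$. So the generators of degree $\leq i$ span a dg submodule. The $i$-th quotient of this filtration is $\Tot(\lin_iF)[-i]$, which lies in perverse degree $i$. The filtration is therefore the perverse truncation, and the result follows.
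\end{proof}

\subsection{Lyubeznik numbers}
Let $E$ be the simple module supported at the origin, and let $e_0$ be its idempotent. By \eqref{eq:A}, the algebra $B=e_0Ae_0$ is the polynomial ring $H^*_G(\pt)$. Assume that $Y$ is nonempty, so that $0\in Y$. The Lyubeznik numbers \cite{Lyu} of $Y$ at the origin are defined by
\[
H^i_{\{0\}}\big(H^{\dim X-j}_Y(S)\big)\cong E^{\oplus\la_{i,j}(Y)}.
\]
Applying Theorem \ref{thm:loccoh} twice gives the following.

\begin{corollary}
Let $e_S$ be the idempotent of the simple module $S$, and let $F_\bullet$ be the minimal graded projective resolution of $e_SAe_Y$ over $A_Y$. Then
\[
\la_{i,j}(Y)=\sum_p\dim\Tor^B_p\big((\lin_{\dim X-j}F)\,e_0,\ \C\big)_{p+i},
\]
where $\Tor$ of a complex denotes hypertor.
\end{corollary}

\end{document}
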